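\documentclass{article}
\usepackage[top=2cm,bottom=2cm,left=2cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cn}{\check{\mathbf{n}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\RH}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\hz}{\hat z}
\newcommand{\bb}[1]{\left\llbracket#1\right\rrbracket}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}

\title{A Frenet Shock Tracking Method for Multidimensional Systems of Conservation Laws: Convergence of Arbitrary Order}
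\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a fully discrete method on a fixed Cartesian grid for hyperbolic systems of conservation laws in $d\ge2$ space dimensions, and we prove that it converges to solutions with a curved shock of unknown location. The normal Frenet coordinate of the shock is one of the unknowns, and each time step is one linear least-squares problem. For polynomials of any degree $k>(d+3)/2$, the errors in the shock position and in the states on both sides are $O(h^k)$. This holds for as long as the solution stays piecewise smooth and the shock stays uniformly stable in the sense of Majda. The result applies to the Euler equations of an ideal gas, with no restriction on the strength of the shock.
\end{abstract}

\section{Introduction}\label{sec:intro}

This article concerns the approximation of shock waves for the hyperbolic system
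\begin{subequations}\label{eq:problem}
\begin{equation}\label{eq:pde}
\p_tu+\sum_{j=1}^d\p_jf_j(u)=0\qquad\text{in }\Omega^+(t)\cup\Omega^-(t),\quad 0<t<T,
\end{equation}
where $u$ takes values in $\R^m$ and the periodic box $\Omega=\R^d/\mathbb Z^d$, $d\ge2$, is divided into $\Omega^+(t)$ and $\Omega^-(t)$ by a moving hypersurface $\Gamma(t)$. Only $u$ and $\Gamma$ at $t=0$ are given. The two sides are coupled by the Rankine--Hugoniot conditions
\begin{equation}\label{eq:rh}
-\sigma\bb{u}+\sum_{j=1}^dn_j\bb{f_j(u)}=0\qquad\text{on }\Gamma(t).
\end{equation}
\end{subequations}
Here $\n=(n_1,\dots,n_d)$ is the unit normal pointing into $\Omega^+(t)$, $\sigma$ is the normal speed of $\Gamma(t)$, and $\bb{g(u)}=g(u^+)-g(u^-)$. The main example is the Euler system of gas dynamics. Majda \cite{Majda1,Majda2} proved that \eqref{eq:problem} has a piecewise smooth solution, locally in time, for compatible data with a uniformly stable shock.

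Such solutions are computed routinely, but the convergence theory of numerical methods stops short of them. It covers discontinuous solutions of scalar equations \cite{Kuznetsov} and of systems in one space dimension \cite{Glimm,Bressan}. For systems in several dimensions there are error estimates for smooth solutions \cite{Strang,CMS}. There are also convergence theorems to measure-valued solutions \cite{FKMT,FLM}, which give strong convergence while a Lipschitz solution exists. These arguments do not reach shocks. Indeed, Riemann data that generate a shock can have infinitely many entropy solutions in two dimensions \cite{KKMM}, so consistency and an entropy inequality do not identify the limit. Accuracy is a further difficulty: even in one dimension, shock capturing schemes of high order generally drop to first order behind a shock \cite{ES}.

Shock fitting and front tracking \cite{Moretti,CGMPY} aim to recover the accuracy by making $\Gamma(t)$ an unknown. Their high-order descendants are the methods closest to ours. They determine the flow and the shock together by minimizing a residual, either on a deforming mesh \cite{ZP,CKK,KC} or with a level set function on a fixed mesh \cite{VK}. High orders have been observed in computations. However, we know of no proof that one of these methods, or any other numerical method, converges at any rate to the general multidimensional shock fronts of Majda's theory. One obstacle is that the linearized conditions \eqref{eq:rh} are in general not dissipative for the usual energy. Majda's estimate rests on the pseudodifferential symmetrizers of Kreiss \cite{Kreiss}, and a Galerkin or finite volume scheme need not inherit it.

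Adjerid, Lin and Meghaichi \cite{ALM1,ALM2} introduced and analyzed the Frenet immersed finite element method for elliptic problems with a given interface; see \cite{LMZ,LLZF} for later developments. They flatten the interface with its normal coordinate and pose the jump conditions on an uncut fictitious element. Their analysis \cite{ALM2} replaces the Frenet map by an affine map, at the price of an $O(h^2)$ perturbation. It then bounds a polynomial on the whole fictitious element by its trace on the interface, using the differential equation and an induction on normal derivatives. The constants obtained in this way do not depend on how the interface cuts the mesh.

We use this idea to obtain a convergent method of arbitrary order for \eqref{eq:problem}. The idea suits shocks because a shock is noncharacteristic and Majda's estimate controls the traces on it. The induction of \cite{ALM2} therefore transfers that estimate to all discrete unknowns near the shock, including those on the wrong side of it. Since the shock is unknown, we compute its normal coordinate along with the flow. The method needs no cut-cell quadrature, no nonlinear solver and no initial guess for the shock path.

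Several other ingredients are borrowed. Least-squares methods inherit the stability of the continuous problem \cite{BG}. We couple neighboring polynomials by a ghost penalty \cite{Burman} and join them by a partition of unity \cite{MB}. The control of a surface unknown through its normal derivative is familiar from trace finite elements \cite{GLR}. The passage from linearized stability to nonlinear convergence follows Strang \cite{Strang}, and the time marching is the recursive least-squares procedure of Kalman filtering \cite{PS}.

\section{Preliminaries and notation}\label{sec:notation}

The fluxes $f_j$ are smooth on an open set $\mathcal U\subset\R^m$. We write $\p_0=\p_t$, $f_0(u)=u$ and $A_j=f_j'$. The symbols $\nabla$ and $D$ denote the gradients in space and in space-time. Let $Q^\pm$ be the space-time regions swept by $\Omega^\pm(t)$, let $\Sigma$ be the surface swept by $\Gamma(t)$ for $0\le t\le T$, and let $D_\Sigma$ be the tangential gradient on $\Sigma$. We denote by $\eta(t,\cdot)$ the signed distance to $\Gamma(t)$, positive in $\Omega^+(t)$. We fix an integer
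\begin{equation}\label{eq:k}
k>\frac{d+3}{2},
\end{equation}
so that $k\ge3$ if $d=2$ and $k\ge4$ if $d=3$. We make three assumptions.
\begin{itemize}
\item[(H1)] There is a smooth symmetric positive definite matrix $S(u)$ such that every $S(u)A_j(u)$ is symmetric. The eigenvalues of $\sum_{j=1}^d\omega_jA_j(u)$ have constant multiplicities for $u\in\mathcal U$ and $\omega\ne0$.
\item[(H2)] Problem \eqref{eq:problem} has a solution for which $\Gamma(t)$ is a closed embedded hypersurface, not necessarily connected, that is the common boundary of $\Omega^+(t)$ and $\Omega^-(t)$. The function $\eta$ is $C^{k+1}$ near $\Sigma$, and $u^\pm\in C^{k+1}(\overline{Q^\pm};\mathcal U)$.
\item[(H3)] At each point of $\Sigma$, the planar shock defined by $u^\pm$ and the tangent plane is a uniformly stable Lax shock.
\end{itemize}

We recall the meaning of (H3). After a rotation in space, write $x=(x',x_d)$. A planar shock with front $x_d=b\cdot(t,x')$ is a triple $a=(u^+,u^-,b)$, $b=(b_0,\dots,b_{d-1})$, that satisfies \eqref{eq:rh}. Put $\tilde A^\pm=A_d(u^\pm)-\sum_{j=0}^{d-1}b_jA_j(u^\pm)$ and
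\begin{equation}\label{eq:model}
L_a^\pm v=\sum_{j=0}^{d-1}A_j(u^\pm)\p_jv+\tilde A^\pm\p_dv\quad(\pm x_d>0),\qquad
B_a(v,\chi)=\sum_{j=0}^{d-1}\bb{f_j(u)}\p_j\chi-\llbracket\tilde Av\rrbracket\quad(x_d=0).
\end{equation}
The shock is a \emph{Lax shock} if both matrices $\tilde A^\pm$ are invertible and the positive eigenvalues of $\tilde A^+$ and the negative eigenvalues of $\tilde A^-$ number $m-1$ in total. It is \emph{uniformly stable} if
\[
|\hat v^+(0)|+|\hat v^-(0)|+|\hat\chi|\le C\,|B_a(v,\chi)(0)|
\]
for all $(v^\pm,\chi)=e^{\lambda t+i\omega\cdot x'}(\hat v^\pm(x_d),\hat\chi)$ such that $\operatorname{Re}\lambda>0$, $|\lambda|^2+|\omega|^2=1$, $L_a^\pm v^\pm=0$ and $\hat v^\pm$ decays as $x_d\to\pm\infty$. The Euler equations of an ideal polytropic gas satisfy (H1), and all their compressive shocks are uniformly stable Lax shocks; see \cite{Majda1} and \cite[Chapter 15]{BS}.

The only result from shock theory used in our proofs is Majda's linear estimate \cite{Majda1}. We state it in the form given by M\'etivier \cite{Metivier}; see also \cite[Chapter 12]{BS}. The block structure condition that it requires follows from (H1) by \cite{MetivierBlock}.

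\begin{theorem}[Majda, M\'etivier]\label{thm:majda}
Assume (H1), and let $a_0$ be a uniformly stable Lax shock. Let $a(t,x)$ be a Lipschitz function on $\R^{1+d}$ with values in a sufficiently small neighborhood of $a_0$, whose values on $x_d=0$ satisfy \eqref{eq:rh}. Then there are constants $C$ and $\gamma_0$ such that
\[
\sum_\pm\norm{v^\pm|_{x_d=0}}_\gamma^2+\gamma^2\norm{\chi}_\gamma^2+\norm{D\chi}_\gamma^2
\le C\Big(\gamma^{-1}\sum_\pm\norm{L_a^\pm v^\pm}_\gamma^2+\norm{B_a(v,\chi)}_\gamma^2\Big)
\]
for all $\gamma\ge\gamma_0$, all $t_*\in(0,T]$ and all compactly supported Lipschitz functions $v^\pm,\chi$ that vanish at $t=0$. Here $\norm{g}_\gamma$ is the $L^2$ norm of $e^{-\gamma t}g$ over the part $0<t<t_*$ of the domain of $g$.
\end{theorem}

Near $\Gamma(t)$, the Frenet map $(s,y)\mapsto y+s\n(t,y)$, $y\in\Gamma(t)$, has the inverse $x\mapsto(\eta,\pi)$, where
\begin{equation}\label{eq:frenet}
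\pi(t,x)=x-\eta\nabla\eta,\qquad|\nabla\eta|=1,\qquad D\eta(t,x)=D\eta(t,\pi(t,x))=(-\sigma,\n).
\end{equation}
We choose the unit of time so that $|\sigma|\le1$. Then
\begin{equation}\label{eq:lip}
|\eta(t,x)-\eta(t',x')|\le|t-t'|+|x-x'|.
\end{equation}
We extend $u^\pm$ to $C^{k+1}$ functions on neighborhoods of $\overline{Q^\pm}$. The operators obtained by linearizing \eqref{eq:problem} are
\begin{equation}\label{eq:LB}
L^\pm v=\sum_{j=0}^d\p_j\big(A_j(u^\pm)v\big),\qquad
B(v,\psi)=\sum_{j=0}^d\bb{f_j(u)}\p_j\psi+\bb{A_\Sigma v}-\psi\bb{A_\Sigma\p_\n u}\quad\text{on }\Sigma,
\end{equation}
where $A_\Sigma^\pm=\sum_{j=0}^d\p_j\eta\,A_j(u^\pm)$. By (H3), the matrices $A^\pm_\Sigma$ have bounded inverses on $\Sigma$. Condition \eqref{eq:rh} reads $\sum_{j=0}^d\p_j\eta\bb{f_j(u)}=0$. Hence the derivatives of $\psi$ in $B$ are tangential, and $B$ depends on $\psi|_\Sigma$ only.

Let $1/h$ be an integer and $t_n=nh$. The \emph{nodes of level $n$} are the points $z=(t_n,x)$ with $x\in h\mathbb Z^d/\mathbb Z^d$. We denote by $\theta_z$ the continuous piecewise multilinear hat function of $z$. Its support $K_z=z+[-h,h]^{1+d}$ is the \emph{fictitious element} of $z$. All polynomials below have total degree at most $k$ in $(t,x)$, and they are evaluated outside $K_z$ when needed.

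We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. The constant $C$ may depend on $k$, $T$, the fluxes and the exact solution, but not on $h$, on $n$, or on the position of the shock in the grid. ``Near $z$'' means within distance $ch$ of $z$, for any fixed $c$. We always assume that $h$ is small enough.

For a function $g$, let $|g|_z^2$ be the mean of $|g|^2$ over $K_z$ computed by the tensor Gauss rule with $k+1$ points in each direction. Then $|g|_z\le\sup_{K_z}|g|$, and the rule is exact when $g$ is a polynomial. By scaling, every polynomial $p$ satisfies
\begin{equation}\label{eq:inverse}
|D^jp|\lesssim h^{-j}|p|_z\ \text{ near }z,\qquad |p|_z^2\lesssim h^{-d-1}\norm{p}_{L^2(\omega)}^2
\end{equation}
for any ball $\omega$ near $z$ with radius $\simeq h$. For a triple of polynomials $V=(v^+,v^-,\psi)$, with $v^\pm$ vector valued and $\psi$ scalar, we set
\[
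\norm{V}_z^2=|v^+|_z^2+|v^-|_z^2+|\psi|_z^2+|D\psi|_z^2 .
\]

\section{A summary of our results}\label{sec:summary}

We now describe the method and the estimates that we prove for it. Each level $n$ is covered by two sets of nodes, $\N_n^+$ and $\N_n^-$. The nodes in $\N_n^\Gamma=\N_n^+\cap\N_n^-$ are called \emph{front nodes}. A node $z\in\N_n^\pm$ carries a polynomial $w_z^\pm$ that approximates $u^\pm$. A front node also carries a polynomial $\phi_z$ that approximates $\eta$, and so it carries a triple $W_z=(w_z^+,w_z^-,\phi_z)$.

For a triple $W=(w^+,w^-,\phi)$ we define the residuals
\begin{equation}\label{eq:residuals}
\G(w)=\sum_{j=0}^d\p_jf_j(w),\qquad
\RH(W)(t,x)=\sum_{j=0}^d\p_j\phi(t,x)\bb{f_j(w)}(t,y),\quad y=x-\phi\nabla\phi(t,x),
\end{equation}
and $\F(W)=\big(\RH(W),\tfrac12(|\nabla\phi|^2-1)\big)$. By \eqref{eq:frenet}, the exact triple $U=(u^+,u^-,\eta)$ satisfies $\F(U)=0$ in a whole neighborhood of $\Sigma$. This is why the jump conditions can be imposed on uncut elements. The derivative of $\RH$ in the direction $V=(v^+,v^-,\psi)$ is
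\begin{equation}\label{eq:Rprime}
\RH'(W)V=\sum_{j=0}^d\Big(\p_j\psi\bb{f_j(w)}(t,y)+\p_j\phi\bb{A_j(w)\big(v+(\dot y\cdot\nabla)w\big)}(t,y)\Big),\qquad\dot y=-\psi\nabla\phi-\phi\nabla\psi,
\end{equation}
where $\phi$, $\psi$, their derivatives and $\dot y$ are evaluated at $(t,x)$. Throughout, $\Lambda=d+2$.

\paragraph{Step 0.} Let $\N_0^\pm$ consist of the nodes of level $0$ with $\pm\eta(z)\ge-(\Lambda+1)h$. Choose starting polynomials, collectively denoted by $W^0$, such that
\begin{equation}\label{eq:start}
|w_z^\pm-u^\pm|\lesssim h^{k+1},\qquad|\phi_z-\eta|\lesssim h^{k+1}\qquad\text{on }K_z\cap\{t\ge0\}.
\end{equation}
They are never changed. One may take Taylor polynomials at $z$ or, for front nodes, at the nearest point of $\Gamma(0)$. These are determined by the initial data, because \eqref{eq:problem} and \eqref{eq:frenet} express time derivatives through space derivatives.

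\paragraph{Step $n\ge1$: prediction.} Each node $z=(t_n,x)$ receives a parent $z^*$ of level $n-1$, as follows.
\begin{itemize}
\item If $\N^\Gamma_{n-1}$ has a node within spatial distance $3\Lambda h$ of $x$, let $z^*$ be a nearest one. Put $z$ in $\N_n^\pm$ if and only if $\pm\phi^{n-1}_{z^*}(z)\ge-(\Lambda+1)h$.
\item Otherwise let $z^*=(t_{n-1},x)$, and put $z$ on the same side as $z^*$.
\end{itemize}
The \emph{predictor} at $z$ consists of the polynomials that the previous solution $W^{n-1}$ attaches to $z^*$. We denote it by $p_z^\pm$ for $z\in\N_n^\pm$, and by the triple $P_z$ for $z\in\N_n^\Gamma$.

\paragraph{Step $n\ge1$: correction.} For $z$ of level $n$ and $s\in\{+,-,\Gamma\}$, let $\N^s(z)$ be the set of nodes in $\N^s_{n-1}\cup\N^s_n$ within spatial distance $3\Lambda h$ of $z$. Define the quadratic functional
\begin{equation}\label{eq:jn}
\begin{split}
j_n(W)={}&h^{d+1}\sum_\pm\sum_{z\in\N_n^\pm}\Big(\big|\G(p_z^\pm)+\G'(p_z^\pm)(w_z^\pm-p_z^\pm)\big|_z^2+h^{-2}\sum_{z'\in\N^\pm(z)}|w_z^\pm-w_{z'}^\pm|_z^2\Big)\\
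&+h^d\sum_{z\in\N_n^\Gamma}\Big(\big|\F(P_z)+\F'(P_z)(W_z-P_z)\big|_z^2+h^{-2}\sum_{z'\in\N^\Gamma(z)}|\phi_z-\phi_{z'}|_z^2\Big).
\end{split}
\end{equation}
Then $W^n$ is the minimizer of $J_n=j_1+\dots+j_n$ over all polynomials attached to the levels $1,\dots,n$.

\medskip
The functionals $j_1,\dots,j_{n-1}$ are not recomputed, and $j_n$ involves only two levels. The method can therefore be run by marching in time. If $\Phi_n(Y)$ is the minimum of $J_n$ with the polynomials of level $n$ fixed at $Y$, then
\begin{equation}\label{eq:march}
\Phi_n(Y)=\min_{Y'}\big(\Phi_{n-1}(Y')+j_n(Y',Y)\big),\qquad n\ge2.
\end{equation}
The minimizer of $\Phi_n$ is the level-$n$ part of $W^n$, which is all that the next prediction uses.

To form the numerical solution from $W^n$, put $\phi_z=\pm h$ at the nodes of $\N_l^\pm\setminus\N_l^\Gamma$. For $0\le t\le t_n$, set
\begin{equation}\label{eq:output}
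w_h^\pm=\sum_{l=0}^n\sum_{z\in\N_l^\pm}\theta_zw_z^\pm,\qquad\phi_h=\sum_z\theta_z\phi_z,\qquad
u_h=\begin{cases}w_h^+&\text{where }\phi_h>0,\\w_h^-&\text{where }\phi_h\le0.\end{cases}
\end{equation}
The computed shock is the zero set of $\phi_h$.

The analysis has two parts. In Section~\ref{sec:stability} we prove that the linear part of $J_n$, with frozen coefficients, controls all the unknowns uniformly in the position of the shock (Theorem~\ref{thm:stability}). In Section~\ref{sec:analysis} we show by induction on $n$ that the actual functional is a small perturbation of this one. The outcome is Theorem~\ref{thm:main}, which gives in particular
\[
\norm{u(t)-u_h(t)}_{L^1(\Omega)}+\sum_\pm\norm{u^\pm(t)-w_h^\pm(t)}_{L^2(\Omega^\pm(t))}+\norm{\rho(t)}_{L^2(\Gamma(t))}\lesssim h^k,
\]
where $\rho$ is the normal distance from the exact shock to the computed one.

\section{The stability inequality on fictitious elements}\label{sec:stability}

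In this section we fix $n\ge1$ with $t_{n+1}\le T$. We assume that the nodes have been classified correctly, in the sense that
\begin{equation}\label{eq:class}
\{z:\pm\eta(z)\ge-\Lambda h\}\subset\N_l^\pm\subset\{z:\pm\eta(z)\ge-(\Lambda+2)h\}
\end{equation}
on each level $l\le n$. Section~\ref{sec:analysis} shows that the method has this property. We write $\Sigma_n$ and $Q_n^\pm$ for the parts of $\Sigma$ and $Q^\pm$ with $t\le t_n$.

\subsection{Geometric estimates}

By \eqref{eq:class}, front nodes satisfy $|\eta(z)|\le(\Lambda+2)h$, so each level has $O(h^{1-d})$ of them. The next lemma collects the other consequences of \eqref{eq:class} that we need.

\begin{lemma}\label{lem:cover}
\begin{itemize}
\item[(i)] If a closed grid cube in $[0,t_n]\times\Omega$ contains a point where $\pm\eta\ge-h$, then all its vertices belong to the sets $\N_l^\pm$.
\item[(ii)] If $z\in\N_l^\pm\setminus\N_l^\Gamma$, then $\pm\eta>h$ on $K_z\cap\{t\ge0\}$.
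\item[(iii)] Every node $z$ of level $l$ is within distance $|\eta(z)|+\sqrt d\,h$ of $\N_l^\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:lip}, $\eta$ varies by at most $(1+\sqrt d)h\le(\Lambda-1)h$ on a grid cube. This gives (i). In (ii) we have $z\notin\N_l^\mp$, so $\pm\eta(z)>\Lambda h$, and the same bound applies. For (iii), take a node of level $l$ within distance $\sqrt d\,h$ of a point of $\Gamma(t_l)$ nearest to $z$. It is a front node by \eqref{eq:class}.
\end{proof}

Following \cite{ALM2}, we approximate the Frenet map near a front node $z=(t_l,x)$ by an affine map. Let $\hz=(t_l,\pi(z))\in\Sigma$ and $\cn=\n(\hz)$. For a point $q=(t,x')$, put
\[
\check\eta(q)=D\eta(\hz)\cdot(q-\hz),\qquad\check\pi(q)=\big(t,\,x'-\check\eta(q)\cn\big).
\]
Taylor's formula gives, near $z$,
\begin{equation}\label{eq:affine}
|\eta-\check\eta|\lesssim h^2,\qquad|D\eta-D\eta(\hz)|\lesssim h,\qquad|(t,\pi(q))-\check\pi(q)|\lesssim h^2.
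\end{equation}

We freeze the operators \eqref{eq:LB} accordingly. For $z\in\N_l^\pm$, let $\check A_j$ be the Taylor polynomial of degree one of $A_j(u^\pm)$ at $z$. Define
\begin{equation}\label{eq:frozen}
\check L_z^\pm v=\sum_{j=0}^d\p_j(\check A_jv),\qquad
\check B_zV=\sum_{j=0}^d\bb{f_j(u)}(\hz)\,\p_j\psi+\bb{A_\Sigma(\hz)\,v\circ\check\pi}-\psi\bb{A_\Sigma\p_\n u}(\hz),
\end{equation}
the second for front nodes only. Both operators map polynomials of degree at most $k$ to polynomials of degree at most $k$.

\begin{lemma}\label{lem:freeze}
For polynomials $v$ and triples of polynomials $V$,
\[
|L^\pm v-\check L_z^\pm v|\lesssim h|v|_z\ \text{ near }z,\qquad|BV-\check B_zV|\lesssim h\norm{V}_z\ \text{ on $\Sigma$ near }z.
\]
\end{lemma}

\begin{proof}
The difference $A_j(u^\pm)-\check A_j$ is $O(h^2)$ and its gradient is $O(h)$. The first estimate thus follows from \eqref{eq:inverse}. The coefficients of $B$ are Lipschitz, so freezing them costs $O(h)\norm{V}_z$. For $q\in\Sigma$ we have $|\check\pi(q)-q|\lesssim h^2$ by \eqref{eq:affine}. Hence $|v^\pm(\check\pi(q))-v^\pm(q)|\lesssim h|v^\pm|_z$ by \eqref{eq:inverse}.
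\end{proof}

\subsection{Preliminary inequalities}

For a front node $z$ of level $l\ge1$, let
\[
\Sigma_z=\{q=(t,y)\in\Sigma:\ |q-\hz|\le h,\ t\le t_l\}.
\]
This patch has measure $\simeq h^d$, whether or not $\Sigma$ meets $K_z$. Each point of $\Sigma$ lies in a bounded number of the patches. The next lemma adapts the induction on normal derivatives in \cite[Section 4.3]{ALM2} to first-order systems.

\begin{lemma}\label{lem:cauchy}
Let $\A=\sum_{j=0}^d\A_j\p_j$ have constant square matrix coefficients, and let $N=\sum_{j=0}^d\p_j\eta(\hz)\A_j$. Suppose that $|\A_j|\lesssim1$ and $|N^{-1}|\lesssim1$. Then every polynomial $p$ satisfies
\begin{equation}\label{eq:cauchy}
|p|_z\lesssim h^{-d/2}\norm{p}_{L^2(\Sigma_z)}+h|\A p|_z .
\end{equation}
\end{lemma}

\begin{proof}
Introduce the affine Frenet coordinates $(s,\xi)$ by $q=\hz+s(0,\cn)+O\xi$, where $O$ is an isometry from $\R^d$ onto the tangent space of $\Sigma$ at $\hz$. Then $s=\check\eta(q)$, and the change of variables and its inverse are uniformly bounded. In these coordinates $\A=N\p_s+\mathcal T$, where $\mathcal T$ is a first-order operator in $\xi$ with bounded constant coefficients.

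Write $p=\sum_is^ip_i(\xi)$ and $\A p=\sum_is^ig_i(\xi)$. Comparing powers of $s$ gives
\[
(i+1)Np_{i+1}=g_i-\mathcal Tp_i,\qquad 0\le i<k.
\]
Let $\norm{\cdot}_\infty$ be the maximum norm on $|\xi|\le h$. By scaling, $h^i\norm{g_i}_\infty\lesssim|\A p|_z$ and $h\norm{\mathcal Tp_i}_\infty\lesssim\norm{p_i}_\infty$. Therefore
\[
h^{i+1}\norm{p_{i+1}}_\infty\lesssim h|\A p|_z+h^i\norm{p_i}_\infty .
\]
Induction on $i$ yields $|p|_z\lesssim\norm{p_0}_\infty+h|\A p|_z$.

Near $\hz$, the surface $\Sigma$ is a graph $s=\kappa(\xi)$ with $|\kappa(\xi)|\lesssim|\xi|^2$. The time component of $q$ does not depend on $s$. Hence $\Sigma_z$ contains the graph over the half ball $H=\{|\xi|\le h/2,\ (O\xi)_0\le0\}$. On $H$ we have $|p_0(\xi)-p(\kappa(\xi),\xi)|\lesssim h|p|_z$ by \eqref{eq:inverse}. It follows that
\[
\norm{p_0}_\infty\lesssim h^{-d/2}\norm{p_0}_{L^2(H)}\lesssim h^{-d/2}\norm{p}_{L^2(\Sigma_z)}+h|p|_z .
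\]
For small $h$ the last term can be absorbed, which proves \eqref{eq:cauchy}.
\end{proof}

We next transfer Theorem~\ref{thm:majda} to the closed front $\Sigma$. Define
\[
X_n(v,\psi)^2=\sum_\pm\Big(\sup_{0\le t\le t_n}\norm{v^\pm(t)}_{L^2(\Omega^\pm(t))}^2+\norm{v^\pm}_{L^2(\Sigma_n)}^2\Big)+\norm{\psi}_{H^1(\Sigma_n)}^2 .
\]

\begin{lemma}\label{lem:continuous}
Let $v^\pm$ be Lipschitz on $\overline{Q_n^\pm}$, let $\psi$ be Lipschitz on $\Sigma_n$, and let all three vanish at $t=0$. Then
\[
X_n(v,\psi)^2\lesssim\sum_\pm\norm{L^\pm v^\pm}_{L^2(Q_n^\pm)}^2+\norm{B(v,\psi)}_{L^2(\Sigma_n)}^2 .
\]
\end{lemma}

\begin{proof}
We use the weighted norms of Theorem~\ref{thm:majda} with $t_*=t_n$, and we omit the sums over $\pm$. Cover $\Sigma$ by finitely many small patches. In each of them, after a rotation in space, $\Sigma$ is a graph $x_d=\varphi(t,x')$ and $\mu=\p_d\eta>0$ on $\Sigma$. The substitution $x_d\mapsto x_d-\varphi$ turns $L^\pm$ into $L_a^\pm$ plus terms of order zero, with $a=(u^+,u^-,D\varphi)$. We extend $a$ from a small closed box in the new variables to $\R^{1+d}$ by composing it with the projection onto the box. If the patches are small enough, Theorem~\ref{thm:majda} applies to the extension.

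On $\Sigma$ we have $\p_j\eta=-\mu\,\p_j\varphi$ for $j<d$, and so $A_\Sigma^\pm=\mu\tilde A^\pm$. By \eqref{eq:rh}, $\bb{f_d(u)}=\sum_{j<d}\p_j\varphi\bb{f_j(u)}$. Hence the first sum in $B$ equals $\sum_{j<d}\bb{f_j(u)}\p_j(\psi|_\Sigma)$ in the variables $(t,x')$. For a smooth cutoff $\zeta$ supported in the patch, we obtain
\[
L_a(\zeta v)=\zeta Lv+O(|v|),\qquad B_a(\zeta v,-\zeta\psi/\mu)=-\mu^{-1}\zeta B(v,\psi)+O(|\psi|).
\]
Apply Theorem~\ref{thm:majda} and sum over cutoffs that form a partition of unity on $\Sigma$. For large $\gamma$ the terms $O(|\psi|)$ are absorbed, and
\begin{equation}\label{eq:boundary}
\norm{v|_\Sigma}_\gamma^2+\gamma^2\norm{\psi}_\gamma^2+\norm{D_\Sigma\psi}_\gamma^2\lesssim\gamma^{-1}\big(\norm{Lv}_\gamma^2+\norm{v}_\gamma^2\big)+\norm{B(v,\psi)}_\gamma^2,
\end{equation}
with a constant independent of $\gamma$. Next, multiply $L^\pm v^\pm$ by $e^{-2\gamma t}S(u^\pm)v^\pm$ and integrate by parts in $Q^\pm$ up to an arbitrary time $t\le t_n$. For large $\gamma$ this gives
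\begin{equation}\label{eq:energy}
\sup_{t\le t_n}e^{-2\gamma t}\norm{v(t)}_{L^2}^2+\gamma\norm{v}_\gamma^2\lesssim\gamma^{-1}\norm{Lv}_\gamma^2+\norm{v|_\Sigma}_\gamma^2 .
\end{equation}
Insert \eqref{eq:boundary} into \eqref{eq:energy}, and fix $\gamma$ so large that $\gamma^{-1}\norm{v}_\gamma^2$ is absorbed. The weight is then bounded above and below on $[0,T]$, and the two inequalities give the claim.
\end{proof}

\subsection{The stability inequality for the discrete unknowns}

Let $\mathcal V_n$ be the space of all families $V$ of polynomials $v_z^\pm$ ($z\in\N_l^\pm$) and $\psi_z$ ($z\in\N_l^\Gamma$), $0\le l\le n$, that are zero on level $0$. We equip it with the norm
\begin{equation}\label{eq:norm}
\tn{V}_n^2=\max_{l\le n}\ h^d\sum_\pm\sum_{z\in\N_l^\pm}|v_z^\pm|_z^2+h^d\sum_{l=1}^n\sum_{z\in\N_l^\Gamma}\norm{V_z}_z^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:sup}
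|v_z^\pm|_z\le h^{-d/2}\tn{V}_n,\qquad\norm{V_z}_z\le h^{-d/2}\tn{V}_n .
\end{equation}
The local residuals of $V$ are zero on level $0$. On the other levels they are
\begin{align*}
r_z^\pm&=|\check L_z^\pm v_z^\pm|_z+h^{-1}\sum_{z'\in\N^\pm(z)}|v_z^\pm-v_{z'}^\pm|_z,\\
r_z^\Gamma&=|\check B_zV_z|_z+|\cn\cdot\nabla\psi_z|_z+h^{-1}\sum_{z'\in\N^\Gamma(z)}|\psi_z-\psi_{z'}|_z .
\end{align*}
We put
\[
r_n(V)^2=\sum_{l=1}^n\Big(h^{d+1}\sum_\pm\sum_{z\in\N_l^\pm}(r_z^\pm)^2+h^d\sum_{z\in\N_l^\Gamma}(r_z^\Gamma)^2\Big).
\]
Finally, we associate with $V$ the Lipschitz functions $v^\pm=\sum_z\theta_zv_z^\pm$ and $\psi=\sum_z\theta_z\psi_z$, which vanish at $t=0$. By Lemma~\ref{lem:cover}(i), the hat functions in these sums add up to one on every grid cube that meets $\overline{Q_n^\pm}$ or $\Sigma_n$, respectively.

\begin{lemma}\label{lem:glue}
For every $V\in\mathcal V_n$ we have $X_n(v,\psi)\lesssim r_n(V)+h\tn{V}_n$.
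\end{lemma}

\begin{proof}
Consider a grid cube between the levels $l-1$ and $l$ that meets $Q_n^\pm$, and let $z_0$ be one of its vertices of level $l$. All its vertices $z$ belong to $\N^\pm(z_0)$. Since $\sum_zD\theta_z=0$ on the cube,
\[
L^\pm v^\pm=\sum_z\theta_zL^\pm v_z^\pm+\sum_z\sum_{j=0}^d\p_j\theta_z\,A_j(u^\pm)(v_z^\pm-v_{z_0}^\pm).
\]
By Lemma~\ref{lem:freeze} and \eqref{eq:inverse}, this is bounded by $C\sum_z(r_z^\pm+h|v_z^\pm|_z)$. If the cube meets $\Sigma_n$, then all its vertices belong to $\N^\Gamma(z_0)$. Almost everywhere on the part of $\Sigma$ in the cube,
\[
B(v,\psi)=\sum_z\theta_zBV_z+\sum_z\sum_{j=0}^d\p_j\theta_z\bb{f_j(u)}(\psi_z-\psi_{z_0}),
\]
which is bounded in the same way by $C\sum_z(r_z^\Gamma+h\norm{V_z}_z)$. The cube has volume $h^{d+1}$, and the part of $\Sigma$ in it has measure $\lesssim h^d$. We sum over the cubes, use $nh\le T$, and apply Lemma~\ref{lem:continuous}.
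\end{proof}

It remains to recover the individual polynomials from $v^\pm$ and $\psi$. For the front nodes, this is the purpose of Lemma~\ref{lem:cauchy}.

\begin{theorem}\label{thm:stability}
If \eqref{eq:class} holds on the levels $0,\dots,n$, then
\[
\tn{V}_n+X_n(v,\psi)\lesssim r_n(V)\qquad\forall V\in\mathcal V_n .
\]
\end{theorem}

\begin{proof}
Let $z$ be a front node of level $l\ge1$. The patch $\Sigma_z$ is covered by grid cubes between the levels $l-1$ and $l$ that meet it. Their vertices are front nodes at spatial distance at most $(\Lambda+3+\sqrt d)h\le3\Lambda h$ from $z$, so they belong to $\N^\Gamma(z)$. Writing $v^\pm-v_z^\pm=\sum_{z'}\theta_{z'}(v_{z'}^\pm-v_z^\pm)$, and similarly for $\psi$, we find
\begin{equation}\label{eq:patch}
|v^\pm-v_z^\pm|\lesssim hr_z^\pm,\qquad|\psi-\psi_z|+|D_\Sigma(\psi-\psi_z)|\lesssim r_z^\Gamma\qquad\text{a.e. on }\Sigma_z .
\end{equation}

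Apply Lemma~\ref{lem:cauchy} to $v_z^\pm$ with $\A=\sum_jA_j(u^\pm(\hz))\p_j$, for which $N=A_\Sigma^\pm(\hz)$. By \eqref{eq:inverse}, $|\A v_z^\pm-\check L_z^\pm v_z^\pm|_z\lesssim|v_z^\pm|_z$. Using \eqref{eq:patch} and absorbing the term $h|v_z^\pm|_z$, we obtain
\begin{equation}\label{eq:vfront}
|v_z^\pm|_z\lesssim h^{-d/2}\norm{v^\pm}_{L^2(\Sigma_z)}+hr_z^\pm .
\end{equation}

Next, apply Lemma~\ref{lem:cauchy} with $\A=\cn\cdot\nabla$, for which $N=1$, to $\psi_z$ and to each component of $D\psi_z$. We have $h|\A D\psi_z|_z\lesssim|\A\psi_z|_z\le r_z^\Gamma$. Moreover, $|D\psi_z|\lesssim|D_\Sigma\psi_z|+|\A\psi_z|$ on $\Sigma_z$, because $(0,\cn)$ is uniformly transversal to $\Sigma_z$. With \eqref{eq:patch}, this gives
\begin{equation}\label{eq:psifront}
|\psi_z|_z+|D\psi_z|_z\lesssim h^{-d/2}\norm{\psi}_{H^1(\Sigma_z)}+r_z^\Gamma .
\end{equation}
Square \eqref{eq:vfront} and \eqref{eq:psifront}, multiply by $h^d$, and sum over all front nodes. The patches have bounded overlap, so the second term of \eqref{eq:norm} is at most $C(X_n(v,\psi)^2+r_n(V)^2)$. This also bounds the contribution of the front nodes to the first term.

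Now let $z\in\N_l^\pm\setminus\N_l^\Gamma$ with $l\ge1$. By Lemma~\ref{lem:cover}(ii), the half element $K_z'=K_z\cap\{t\le t_l\}$ lies in $\overline{Q_n^\pm}$. As in \eqref{eq:patch}, $|v^\pm-v_z^\pm|\lesssim hr_z^\pm$ on $K_z'$. Hence \eqref{eq:inverse} gives
\[
h^d|v_z^\pm|_z^2\lesssim h^{-1}\norm{v^\pm}_{L^2(K_z')}^2+h^{d+2}(r_z^\pm)^2 .
\]
The sum over one level is at most $C(\sup_t\norm{v^\pm(t)}^2_{L^2(\Omega^\pm(t))}+r_n(V)^2)$.

Altogether, $\tn{V}_n\lesssim X_n(v,\psi)+r_n(V)$. We combine this with Lemma~\ref{lem:glue} and absorb the term $h\tn{V}_n$.
\end{proof}

\section{The analysis of the shock tracking method}\label{sec:analysis}

We compare the numerical solution with the following family $U_h$ of polynomials $u_z^\pm$ and $\eta_z$. On level $0$ they are the starting polynomials. On the other levels they are the Taylor polynomials of degree $k$ of $u^\pm$ and $\eta$ at $z$. At a front node we write $U_z=(u_z^+,u_z^-,\eta_z)$. By Taylor's formula, \eqref{eq:start} and \eqref{eq:inverse}, at all points near $z$ with $0\le t\le T$ we have
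\begin{equation}\label{eq:taylor}
|D^j(u_z^\pm-u^\pm)|\lesssim h^{k+1-j},\qquad|D^j(\eta_z-\eta)|\lesssim h^{k+1-j},\qquad j=0,1,2 .
\end{equation}
The first lemma relates the residuals in \eqref{eq:jn} to the frozen operators \eqref{eq:frozen}.

\begin{lemma}\label{lem:linearize}
Let $z$ be a node of a level $l\ge1$ on which \eqref{eq:class} holds, with $t_{l+1}\le T$.
\begin{itemize}
\item[(i)] Let $z\in\N_l^\pm$, and let $p=u_z^\pm+e$ for a polynomial $e$ with $|e|_z\le h$. Then, for all polynomials $v$,
\[
\G(p)+\G'(p)(v-e)=g_z+\check L_z^\pm v+M_zv,
\]
where $g_z$ does not depend on $v$, $M_z$ is linear, and
\[
|g_z|_z\lesssim h^k+h^{-1}|e|_z^2,\qquad|M_zv|_z\lesssim(h+h^{-1}|e|_z)|v|_z .
\]
\item[(ii)] Let $z\in\N_l^\Gamma$, and let $P=U_z+E$ for a triple of polynomials $E$ with $\norm{E}_z\le h$. Then, for all triples of polynomials $V$,
\[
\F(P)+\F'(P)(V-E)=g_z^\Gamma+(\check B_zV,\ \cn\cdot\nabla\psi)+M_z^\Gamma V,
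\]
where $g_z^\Gamma$ does not depend on $V$, $M_z^\Gamma$ is linear, and
\[
|g_z^\Gamma|_z\lesssim h^k+h^{-1}\norm{E}_z^2,\qquad|M_z^\Gamma V|_z\lesssim(h+h^{-1}\norm{E}_z)\norm{V}_z .
\]
\end{itemize}
\end{lemma}

\begin{proof}
All estimates in this proof hold pointwise on $K_z$.

(i) The function $\G(u^\pm)$ is $C^k$ and vanishes on $Q^\pm$. By \eqref{eq:class}, $K_z$ lies within distance $O(h)$ of $Q^\pm$, so $\G(u^\pm)=O(h^k)$ there. By \eqref{eq:taylor}, $\G(u_z^\pm)=O(h^k)$ as well. By \eqref{eq:taylor} and Lemma~\ref{lem:freeze},
\[
\G'(u_z^\pm)v=\check L_z^\pm v+O(h)|v|_z .
\]
If $w$ lies on the segment from $u_z^\pm$ to $p$, then near $z$ it takes values in a fixed compact subset of $\mathcal U$, and $|Dw|\lesssim1$ by \eqref{eq:inverse}. Hence
\[
|\G''(w)(v_1,v_2)|=\Big|\sum_j\p_j\big(f_j''(w)(v_1,v_2)\big)\Big|\lesssim h^{-1}|v_1|_z|v_2|_z .
\]
Set $g_z=\G(p)-\G'(p)e$ and $M_z=\G'(p)-\check L_z^\pm$. Taylor's formula on the segment gives
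\[
|g_z-\G(u_z^\pm)|\lesssim h^{-1}|e|_z^2,\qquad|\G'(p)v-\G'(u_z^\pm)v|\lesssim h^{-1}|e|_z|v|_z,
\]
which proves (i).

(ii) We verify the same three properties for $\F$. First, $|\eta|\lesssim h$ on $K_z$. By \eqref{eq:taylor}, the point $y=x-\eta_z\nabla\eta_z$ therefore equals $\pi(t,x)+O(h^{k+1})$, and $D\eta_z=D\eta+O(h^k)$. Since $\F(U)=0$, it follows that $\F(U_z)=O(h^k)$.

Second, evaluate \eqref{eq:Rprime} at $W=U_z$. By \eqref{eq:affine} and \eqref{eq:taylor},
\[
(t,y)=\check\pi(t,x)+O(h^2),\qquad\dot y=-\psi\cn+O(h)\norm{V}_z .
\]
Thus $v^\pm(t,y)=v^\pm\circ\check\pi+O(h)\norm{V}_z$. The quantities $D\eta_z$, $u_z^\pm(t,y)$ and $\nabla u_z^\pm(t,y)$ differ by $O(h)$ from the values of $D\eta$, $u^\pm$ and $\nabla u^\pm$ at $\hz$. The derivative of the second component of $\F$ is $\nabla\eta_z\cdot\nabla\psi$. Therefore
\[
\F'(U_z)V=(\check B_zV,\ \cn\cdot\nabla\psi)+O(h)\norm{V}_z .
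\]

Third, let $W=(w^+,w^-,\phi)$ lie on the segment from $U_z$ to $P$. Near $z$, the functions $w^\pm$ take values in a fixed compact subset of $\mathcal U$, and
\[
|\phi|\lesssim h,\qquad|D\phi|+|Dw^\pm|\lesssim1,\qquad|D^2w^\pm|\lesssim h^{-1}.
\]
In particular, $(t,y)$ is near $z$. The variations of $y$ in the directions $V_1,V_2$ satisfy
\[
|\dot y_i|\lesssim\norm{V_i}_z,\qquad|\ddot y|=|\psi_1\nabla\psi_2+\psi_2\nabla\psi_1|\lesssim\norm{V_1}_z\norm{V_2}_z .
\]
The first variation of $w^\pm(t,y)$ is $v_i^\pm+(\dot y_i\cdot\nabla)w^\pm=O(\norm{V_i}_z)$. Its second variation is
\[
(\dot y_2\cdot\nabla)v_1^\pm+(\dot y_1\cdot\nabla)v_2^\pm+\nabla^2w^\pm(\dot y_1,\dot y_2)+(\ddot y\cdot\nabla)w^\pm=O\big(h^{-1}\norm{V_1}_z\norm{V_2}_z\big).
\]
Now $\F(W)$ is a smooth function of $D\phi(t,x)$ and $w^\pm(t,y)$. The chain rule gives $|\F''(W)(V_1,V_2)|\lesssim h^{-1}\norm{V_1}_z\norm{V_2}_z$, and we conclude as in (i).
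\end{proof}

We can now run the induction on the time step. It shows both that the method is well defined and that it stays close to $U_h$.

\begin{lemma}\label{lem:induction}
There are constants $C_*\ge1$ and $h_0>0$ with the following property. If $h\le h_0$ and $t_{n+1}\le T$, then \eqref{eq:class} holds on level $n$, the minimizer $W^n$ exists and is unique, and $V^n=W^n-U_h\in\mathcal V_n$ satisfies
\begin{equation}\label{eq:hyp}
\tn{V^n}_n\le C_*h^k,\qquad r_n(V^n)\lesssim h^k .
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$, property \eqref{eq:class} holds by construction and $V^0=0$. Let $n\ge1$, and assume the assertions for the steps $0,\dots,n-1$. In this proof, the constants hidden in $\lesssim$ do not depend on $C_*$. We choose $C_*$ at the end, and $h_0$ depends on $C_*$ but not on $n$.

\emph{Classification.} Let $z=(t_n,x)$. If its parent $z^*$ is given by the first rule, then \eqref{eq:sup}, \eqref{eq:taylor} and \eqref{eq:hyp} yield
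\[
|\phi^{n-1}_{z^*}(z)-\eta(z)|\lesssim C_*h^{k-d/2}.
\]
This is at most $h$ for small $h$, so $z$ is classified in accordance with \eqref{eq:class}. If the second rule applies, then Lemma~\ref{lem:cover}(iii) gives $|\eta(z^*)|>(3\Lambda-\sqrt d)h\ge(\Lambda+3)h$. By \eqref{eq:lip}, $|\eta(z)|>(\Lambda+2)h$, and $\eta(z)$ has the sign of $\eta(z^*)$. Thus \eqref{eq:class} holds on level $n$.

\emph{Predictors.} For a node $z$ of level $l$ with $1\le l\le n$, let $e_z^\pm=p_z^\pm-u_z^\pm$ and $E_z=P_z-U_z$. The parent $z^*$ is near $z$, and the parent of a front node is a front node. By \eqref{eq:inverse} and \eqref{eq:taylor},
\[
|e_z^\pm|_z\lesssim|v^{l-1,\pm}_{z^*}|_{z^*}+h^{k+1},\qquad\norm{E_z}_z\lesssim\norm{V^{l-1}_{z^*}}_{z^*}+h^k .
\]
Each node is the parent of a bounded number of nodes. Hence \eqref{eq:hyp} at step $l-1$ implies
\begin{equation}\label{eq:pred}
h^d\sum_\pm\sum_{z\in\N_l^\pm}|e_z^\pm|_z^2+h^d\sum_{z\in\N_l^\Gamma}\norm{E_z}_z^2\lesssim C_*^2h^{2k},\qquad1\le l\le n .
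\end{equation}
Let $\delta$ be the largest of all the numbers $|e_z^\pm|_z$ and $\norm{E_z}_z$. Then $\delta\lesssim C_*h^{k-d/2}$. In particular $\delta\le h$ for small $h$, and Lemma~\ref{lem:linearize} applies at every node.

\emph{The least-squares problem.} Collect the weighted Gauss point values of all the terms of $J_n$ into one vector. By Lemma~\ref{lem:linearize},
\begin{equation}\label{eq:split}
J_n(U_h+V)=\norm{g+\LL V+\MM V}^2\qquad\forall V\in\mathcal V_n,
\end{equation}
where $\norm{\cdot}$ is the Euclidean norm. The linear map $\LL$ consists of the frozen operators and the penalized differences of $V$, so that $\norm{\LL V}\simeq r_n(V)$. By Theorem~\ref{thm:stability}, there is a constant $C_1$ such that
\begin{equation}\label{eq:Lstab}
\tn{V}_n\le C_1\norm{\LL V}.
\end{equation}
The map $\MM$ consists of the terms $M_z$ and $M_z^\Gamma$. Since $nh\le T$,
\begin{equation}\label{eq:Msmall}
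\norm{\MM V}\lesssim(h+\delta/h)\tn{V}_n,\qquad\text{and hence}\qquad\norm{\MM V}\le\tfrac12\norm{\LL V}
\end{equation}
for small $h$. Here we used $\delta/h\lesssim C_*h^{k-1-d/2}$.

The vector $g$ consists of the terms $g_z$ and $g_z^\Gamma$, and of the penalized differences of $U_h$ divided by $h$. The latter are $O(h^k)$ by \eqref{eq:taylor}. There are $O(h^{-d-1})$ nodes with weight $h^{d+1}$ and $O(h^{-d})$ front nodes with weight $h^d$. Summing \eqref{eq:pred} over the $n\le T/h$ levels, we obtain
\begin{equation}\label{eq:gbound}
\norm{g}\le C_2h^k+C\,\frac{\delta}{h}\,n^{1/2}C_*h^k\le\big(C_2+C'C_*^2h^{k-(d+3)/2}\big)h^k,
\end{equation}
where $C_2$, $C$ and $C'$ do not depend on $C_*$. By \eqref{eq:k}, we have $\norm{g}\le2C_2h^k$ for small $h$.

By \eqref{eq:Lstab} and \eqref{eq:Msmall}, the map $\LL+\MM$ is injective. So \eqref{eq:split} has a unique minimizer $V^n$, and $(\LL+\MM)V^n$ is the orthogonal projection of $-g$ onto the range of $\LL+\MM$. Therefore
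\[
\norm{\LL V^n}\le2\norm{(\LL+\MM)V^n}\le2\norm{g}\le4C_2h^k .
\]
With $C_*=\max\{1,4C_1C_2\}$, this proves \eqref{eq:hyp} at step $n$.
\end{proof}

Our main result follows.

\begin{theorem}\label{thm:main}
Assume (H1)--(H3), \eqref{eq:k} and \eqref{eq:start}. There is $h_0>0$ such that, for $h\le h_0$, every step $n\ge1$ with $t_{n+1}\le T$ is well defined, and the functions \eqref{eq:output} formed from $W^n$ have the following properties.
\begin{itemize}
\item[(i)] The states and their traces converge up to the shock:
\[
\sum_\pm\Big(\sup_{t\le t_n}\norm{u^\pm-w_h^\pm}_{L^2(\Omega^\pm(t))}+\norm{u^\pm-w_h^\pm}_{L^2(\Sigma_n)}\Big)+\norm{\phi_h}_{H^1(\Sigma_n)}\lesssim h^k .
\]
\item[(ii)] For each $t\le t_n$, the computed shock is a normal graph $\{y+\rho(t,y)\n(t,y):y\in\Gamma(t)\}$, and
\[
\norm{\rho(t)}_{L^2(\Gamma(t))}+\norm{u(t)-u_h(t)}_{L^1(\Omega)}\lesssim h^k .
\]
\item[(iii)] The normal equations of $J_n$ have condition number $O(h^{-2})$ in any basis that is orthonormal for
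\[
\norm{V}_0^2=\sum_{l=1}^n\Big(h^{d+1}\sum_\pm\sum_{z\in\N_l^\pm}|v_z^\pm|_z^2+h^d\sum_{z\in\N_l^\Gamma}\big(|v_z^+|_z^2+|v_z^-|_z^2+|\psi_z|_z^2\big)\Big).
\]
\end{itemize}
In particular, these conclusions hold for every solution of the Euler equations of an ideal polytropic gas that satisfies (H2) and whose front is a compressive shock at each point.
\end{theorem}

\begin{proof}
The steps are well defined by Lemma~\ref{lem:induction}. Let $v^\pm$ and $\psi$ be the functions associated with $V^n$. By Theorem~\ref{thm:stability} and \eqref{eq:hyp}, $X_n(v,\psi)\lesssim h^k$.

(i) By Lemma~\ref{lem:cover}(i),
\begin{equation}\label{eq:errsplit}
w_h^\pm-u^\pm=v^\pm+\sum_z\theta_z(u_z^\pm-u^\pm)\ \text{ where }\pm\eta\ge-h,\qquad
\phi_h-\eta=\psi+\sum_z\theta_z(\eta_z-\eta)\ \text{ where }|\eta|\le h.
\end{equation}
By \eqref{eq:taylor}, the two sums are $O(h^{k+1})$ and their gradients are $O(h^k)$. Since $\eta=0$ on $\Sigma$, this proves (i).

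(ii) By \eqref{eq:sup} and \eqref{eq:hyp}, every front node satisfies $|\phi_z-\eta|\lesssim h^{k-d/2}$ on $K_z\cap\{t\ge0\}$. This is at most $h/2$ for small $h$. Together with Lemma~\ref{lem:cover}(ii), it shows that $\phi_h$ has the sign of $\eta$ wherever $|\eta|\ge h$.

In the strip $|\eta|\le h$, \eqref{eq:errsplit} shows that $\phi_h-\eta$ is Lipschitz along each normal line with constant $O(h^{k-1-d/2})$, which is at most $1/2$ for small $h$. For $y\in\Gamma(t)$, the function $s\mapsto\phi_h(t,y+s\n)$ is therefore increasing on $[-h,h]$ with slope at least $1/2$. It has exactly one zero $s=\rho(t,y)$, and $|\rho(t,y)|\le2|\phi_h(t,y)|$. Since $\psi$ vanishes at $t=0$, integration along the normal trajectories of the front gives $\norm{\psi(t)}_{L^2(\Gamma(t))}\lesssim\norm{\psi}_{H^1(\Sigma_n)}$. Hence $\norm{\rho(t)}_{L^2(\Gamma(t))}\lesssim h^k$.

The region between the two shocks has measure $\lesssim\norm{\rho(t)}_{L^1(\Gamma(t))}\lesssim h^k$. Both $u$ and $u_h$ are bounded there, by \eqref{eq:errsplit} and \eqref{eq:sup}. Almost everywhere else, $u-u_h=u^\pm-w_h^\pm$ in $\Omega^\pm(t)$, and (i) applies. This proves (ii).

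(iii) By \eqref{eq:Lstab}, \eqref{eq:Msmall} and \eqref{eq:inverse},
\[
\norm{V}_0\lesssim\tn{V}_n\lesssim\norm{(\LL+\MM)V}\lesssim r_n(V)\lesssim h^{-1}\norm{V}_0 .
\]

The last assertion holds because (H1) and (H3) are known for the ideal gas, as recalled in Section~\ref{sec:notation}.
\end{proof}

\section{Conclusion}

We have given a fully discrete method that converges with arbitrarily high order to multidimensional shock solutions of hyperbolic systems, including the Euler equations. It works on a fixed Cartesian grid and starts from the initial data alone. Neither the strength of the shock, its displacement, nor the length of the time interval has to be small. The analysis has two main components. A Frenet inequality on fictitious elements turns Majda's control of the traces into control of all the discrete unknowns, uniformly in the position of the shock. An induction in time then keeps the predicted shock close enough to the exact one for a single linearization per step to suffice.

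The result has limits. It does not cover the formation or interaction of shocks, contact discontinuities, or shocks that are only weakly stable. The rate $h^k$ is that of best approximation for the front in $H^1$, but it is one order below that of best approximation for the states in $L^2$. The method is conservative only up to $O(h^k)$. It is also much more expensive than an explicit scheme, because the recursion \eqref{eq:march} carries a dense matrix, and we report no computations. Whether an explicit local scheme can be proved to converge to these solutions is a question that we leave open.

\begin{thebibliography}{99}\small

\bibitem{ALM1} S.~Adjerid, T.~Lin and H.~Meghaichi, \emph{A high order geometry conforming immersed finite element for elliptic interface problems}, Comput. Methods Appl. Mech. Engrg. 420 (2024), 116703.

\bibitem{ALM2} S.~Adjerid, T.~Lin and H.~Meghaichi, \emph{The Frenet immersed finite element method for elliptic interface problems: An error analysis}, arXiv:2411.12884 (2024).

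\bibitem{BS} S.~Benzoni-Gavage and D.~Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations: First-Order Systems and Applications}, Oxford University Press, 2007.

\bibitem{BG} P.~B. Bochev and M.~D. Gunzburger, \emph{Least-Squares Finite Element Methods}, Springer, 2009.

\bibitem{Bressan} A.~Bressan, \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.

\bibitem{Burman} E.~Burman, \emph{Ghost penalty}, C. R. Math. Acad. Sci. Paris 348 (2010), 1217--1220.

\bibitem{CMS} C.~Canc\`es, H.~Mathis and N.~Seguin, \emph{Error estimate for time-explicit finite volume approximation of strong solutions to systems of conservation laws}, SIAM J. Numer. Anal. 54 (2016), 1263--1287.

\bibitem{CGMPY} I-L.~Chern, J.~Glimm, O.~McBryan, B.~Plohr and S.~Yaniv, \emph{Front tracking for gas dynamics}, J. Comput. Phys. 62 (1986), 83--110.

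\bibitem{CKK} A.~Corrigan, A.~D. Kercher and D.~A. Kessler, \emph{A moving discontinuous Galerkin finite element method for flows with interfaces}, Internat. J. Numer. Methods Fluids 89 (2019), 362--406.

\bibitem{ES} B.~Engquist and B.~Sj\"ogreen, \emph{The convergence rate of finite difference schemes in the presence of shocks}, SIAM J. Numer. Anal. 35 (1998), 2464--2485.

\bibitem{FLM} E.~Feireisl, M.~Luk\'a\v{c}ov\'a-Medvid'ov\'a and H.~Mizerov\'a, \emph{Convergence of finite volume schemes for the Euler equations via dissipative measure-valued solutions}, Found. Comput. Math. 20 (2020), 923--966.

\bibitem{FKMT} U.~S. Fjordholm, R.~K\"appeli, S.~Mishra and E.~Tadmor, \emph{Construction of approximate entropy measure-valued solutions for hyperbolic systems of conservation laws}, Found. Comput. Math. 17 (2017), 763--827.

\bibitem{Glimm} J.~Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965), 697--715.

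\bibitem{GLR} J.~Grande, C.~Lehrenfeld and A.~Reusken, \emph{Analysis of a high-order trace finite element method for PDEs on level set surfaces}, SIAM J. Numer. Anal. 56 (2018), 228--255.

\bibitem{KC} A.~D. Kercher and A.~Corrigan, \emph{A least-squares formulation of the moving discontinuous Galerkin finite element method with interface condition enforcement}, Comput. Math. Appl. 95 (2021), 143--171.

\bibitem{KKMM} C.~Klingenberg, O.~Kreml, V.~M\'acha and S.~Markfelder, \emph{Shocks make the Riemann problem for the full Euler system in multiple space dimensions ill-posed}, Nonlinearity 33 (2020), 6517--6540.

\bibitem{Kreiss} H.-O. Kreiss, \emph{Initial boundary value problems for hyperbolic systems}, Comm. Pure Appl. Math. 23 (1970), 277--298.

\bibitem{Kuznetsov} N.~N. Kuznetsov, \emph{Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation}, USSR Comput. Math. Math. Phys. 16 (1976), 105--119.

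\bibitem{LLZF} Y.~Lin, T.~Lin, X.~Zhang and M.~Feng, \emph{Geometry-conforming finite element methods for interface problems on fitted and unfitted meshes}, arXiv:2608.14484 (2026).

\bibitem{LMZ} F.~Liu, H.~Meghaichi and X.~Zhang, \emph{A priori error analysis of a high-order selective discontinuous Galerkin method for elliptic interface problems}, arXiv:2605.19039 (2026).

\bibitem{Majda1} A.~Majda, \emph{The stability of multidimensional shock fronts}, Mem. Amer. Math. Soc. 41 (1983), no.~275.

\bibitem{Majda2} A.~Majda, \emph{The existence of multidimensional shock fronts}, Mem. Amer. Math. Soc. 43 (1983), no.~281.

\bibitem{MB} J.~M. Melenk and I.~Babu\v{s}ka, \emph{The partition of unity finite element method: Basic theory and applications}, Comput. Methods Appl. Mech. Engrg. 139 (1996), 289--314.

\bibitem{MetivierBlock} G.~M\'etivier, \emph{The block structure condition for symmetric hyperbolic systems}, Bull. London Math. Soc. 32 (2000), 689--702.

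\bibitem{Metivier} G.~M\'etivier, \emph{Stability of multidimensional shocks}, in Advances in the Theory of Shock Waves, Birkh\"auser, 2001, 25--103.

\bibitem{Moretti} G.~Moretti, \emph{Thirty-six years of shock fitting}, Comput. Fluids 31 (2002), 719--723.

\bibitem{PS} C.~C. Paige and M.~A. Saunders, \emph{Least squares estimation of discrete linear dynamic systems using orthogonal transformations}, SIAM J. Numer. Anal. 14 (1977), 180--193.

\bibitem{Strang} G.~Strang, \emph{Accurate partial difference methods II. Non-linear problems}, Numer. Math. 6 (1964), 37--46.

\bibitem{VK} J.~Vandergrift and F.~Kummer, \emph{An extended discontinuous Galerkin shock tracking method}, Internat. J. Numer. Methods Fluids 96 (2024).

\bibitem{ZP} M.~J. Zahr and P.-O. Persson, \emph{An optimization-based approach for high-order accurate discretization of conservation laws with discontinuous solutions}, J. Comput. Phys. 365 (2018), 105--134.

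\end{thebibliography}

\end{document}
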